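# Tilting bundles from quantization lie in magic windows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Derived equivalences between the symplectic resolutions of a Higgs branch can be built by quantization in characteristic $p$, following Bezrukavnikov and Kaledin, or from the magic windows of Halpern-Leistner and Sam. We prove that these constructions agree, for any reductive gauge group with flat moment map. The tilting bundles on all the resolutions are restrictions of one Cohen–Macaulay sheaf, obtained from the modular Weil representation. We also show that the Weil representation imposes a window condition on the quantization of an arbitrary symplectic variety.

## 1. Introduction

Fix a connected complex reductive group $G$ and a representation $N$. Let $\mu$ be the moment map on $M=T^*N$, and put $C=\mu^{-1}(0)$. The GIT quotients $X_\theta=C^\theta/G$ are the resolved **Higgs branches**. We assume that $\mu$ is flat and that the generic quotients are symplectic resolutions (Assumption 2.1). Examples include smooth hypertoric varieties and Nakajima varieties with flat moment map, such as those of finite or affine type with dominant weight [BL, §2].

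Two theories describe the derived categories of these varieties.

Bezrukavnikov and Kaledin [BK, Ka] quantize $X_\theta$ in characteristic $p$, split the resulting Azumaya algebra, and lift the splitting bundle to characteristic $0$. This produces tilting generators, which we call **Kaledin generators**. Changing the quantization parameter gives wall-crossing functors.

Halpern-Leistner and Sam [HLS] attach a **window** $\mathcal W_\Delta\subset D^b([C/G])$ to each alcove $\Delta$ of an explicit periodic arrangement. Every restriction functor $\mathcal W_\Delta\to D^b(X_\theta)$ is an equivalence. Composing these functors and their inverses gives an action of a fundamental group.

Webster [W] made the first theory explicit for Coulomb branches and asked how it compares with the second. The existence of the quantization action and its comparison with windows also form part of [WC, Conj. 1.5]; see [Ok, §3.2] for the surrounding program. Our main result is the following.

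**Theorem A.** *Fix a finite set $\mathcal D$ of alcoves and a sufficiently large prime $p$. For each $\Delta\in\mathcal D$, the category $\mathcal W_\Delta$ has a tilting generator $\mathcal T_\Delta$ which is a maximal Cohen–Macaulay sheaf on $C$. Its restriction to every $X_\theta$ is a Kaledin generator lifted from characteristic $p$.*

*These generators identify Kaledin's equivalences and the wall-crossing functors with the window equivalences. In particular, the wall-crossing functors define an action of the fundamental group, and it is the action of Halpern-Leistner and Sam.*

Splitting bundles are unique only up to line bundles, and $\mathcal T_\Delta$ makes this choice on all resolutions at once. The wall-crossing functors do not depend on the choice.

In characteristic $p$, the sheaf has a closed formula. Let $W$ be the quotient of $k[N]$ by the $p$th powers of the coordinates. For a character $\lambda$ of $G$, put
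$$\delta(\lambda)=\frac1p\Big(\lambda-\frac{p-1}{2}\det N\Big)\in X^*(G)_{\mathbb R}.$$

**Theorem B.** *For $p\gg0$, the module $W$ extends to an equivariant splitting module $\widehat W$ for the Weyl algebra on the formal neighborhood of $0$ in $C^{(1)}$. The coinvariants*
$$(\widehat W\otimes k_\lambda)_{\mathfrak g}$$
*algebraize to a sheaf which splits the quantization of every $X_\theta$ with parameter $\lambda$, near the central fiber.*

*There is a constant $c$, independent of $p$, with the following property. If $\delta(\lambda)$ lies in an alcove $\Delta$, at distance greater than $c/p$ from its walls, then this sheaf lies in the window of $\Delta$ and the splitting bundles are tilting generators.*

The appearance of a window does not depend on having a quotient presentation. In odd characteristic, $Sp_{2n}$ has an algebraic Weil representation of dimension $p^n$. Thus any symplectic vector bundle $\mathcal V$ has an associated bundle $W(\mathcal V)$.

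**Theorem C.** *Let $X$ be any smooth symplectic variety in characteristic $p>2$, with a Frobenius-constant quantization. The Frobenius pullback of its Azumaya algebra degenerates canonically to $\mathcal End\,W(T_X)$.*

*If $T_X$ restricts to $\bigoplus_i\mathcal O(d_i)\oplus\mathcal O(-d_i)$ on a rational curve, with $d_i\ge0$, then each line summand of a splitting bundle on that curve has degree within $\frac{p-1}{2p}\sum d_i$ of the average.*

The closest earlier results are the computations of the splitting bundle when $G$ is a torus, by Stadnik [St] and McBreen–Webster [MW]. We use quantum Hamiltonian reduction in characteristic $p$ as developed in [BFG, BL]. Windows for quasi-symmetric representations go back to Špenko and Van den Bergh [SV]. Hyperplanes coming from unstable strata appear in McGerty and Nevins's work on localization in characteristic $0$ [MN]. Losev [Lo] studies $p$-alcoves in the presence of a torus with isolated fixed points; we need no such torus.

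We do not prove the monodromy conjecture stated in [W], or Koszulity of the tilting algebras. Nor do we claim that localization fails at every wall of the window arrangement.

### 1.1. Motivation from the Weil representation

Let $\varphi_1,\dots,\varphi_d$ be the weights of $N$. The weights of $W$ are $-\sum a_i\varphi_i$ with $0\le a_i<p$. After centering them and dividing by $p$, their convex hull approaches
$$\nabla=\sum_i[-\tfrac12,\tfrac12]\,\varphi_i .$$
This is the polytope that defines the windows. Taking Lie algebra homology moves weights by a bounded amount, and after division by $p$ this error is too small to reach a new lattice point.

### 1.2. Outline of the proof

For nonabelian $G$, this estimate is not enough by itself, because $G$ is not linearly reductive in characteristic $p$ and $C$ is singular. Section 2 constructs the equivariant splitting and uses the weight estimate to algebraize it. Section 3 compares Ext groups on $[C/G]$ and $X_\theta$, proves generation, and lifts to characteristic $0$. Section 4 treats wall-crossing. Section 5 proves Theorem C and is independent of the rest.

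## 2. Quantized Higgs branches

### 2.1. Background

Let $T\subset G$ be a maximal torus and put $V=M\times\mathfrak g$. A character $\theta$ of $G$ is **generic** if it lies in no proper subspace of $X^*(T)_{\mathbb R}$ spanned by weights of $V$. A superscript $\theta$ denotes the semistable locus.

**Assumption 2.1.** The map $\mu$ is flat, and generic characters exist. For each generic $\theta$, the group $G$ acts freely on the nonempty set $C^\theta$, and $X_\theta$ is birational to its affinization.

Write $L_\chi$ for the descent of $\mathcal O\otimes\chi$ to $X_\theta$. Our sign convention makes $L_\theta$ ample.

The generic characters fall into finitely many open cones. By the Hilbert–Mumford criterion, $V^\theta$ is constant on each cone and consists of stable points. If $\chi$ lies in the closed cone of $\theta$, then $L_\chi$ is semiample. Scaling of $M$ gives all the $\mathbb G_m$-actions used below.

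For a cocharacter $\gamma$ of $T$, put $\eta_\gamma=\sum_i|\langle\gamma,\varphi_i\rangle|$. The polytope $\nabla$ has nonempty interior, and its support function is $\eta_\gamma/2$. The **walls** in $X^*(G)_{\mathbb R}$ are given by
$$\langle\gamma,\delta\rangle+\eta_\gamma/2\in\mathbb Z,$$
where $\gamma$ is a primitive normal to a facet of $\nabla$. These are hyperplanes because generic characters exist. The components of their complement are the **alcoves**, and there are finitely many up to translation by $X^*(G)$.

The set $\Lambda_\Delta=(\delta+\nabla)\cap X^*(T)$ is independent of $\delta\in\Delta$. The category $\mathcal W_\Delta$ consists of the complexes on $[C/G]$ whose pushforward to $[M/G]$ is generated by bundles $E\otimes\mathcal O_M$, where $E$ has weights in $\Lambda_\Delta$. We use the following result of [HLS, §§5–6], which is proved there by passing to graded matrix factorizations on $V$:

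> Restriction $\operatorname{res}_{\Delta,\theta}\colon\mathcal W_\Delta\to D^b(X_\theta)$ is an equivalence. The functors $\operatorname{res}_{\Delta',\theta}^{-1}\operatorname{res}_{\Delta,\theta}$, together with twists by characters, represent the fundamental groupoid of the complexified wall complement modulo $X^*(G)$.

Call a pair $(\Delta,\Delta')$ **$\theta$-positive** if the set of differences $\Delta'-\Delta$ meets the closed cone of $\theta$. The pair $(\Delta,\Delta)$ is always $\theta$-positive.

**Lemma 2.2.** *Suppose $(\Delta,\Delta')$ is $\theta$-positive, and $E,E'$ have weights in $\Lambda_\Delta,\Lambda_{\Delta'}$ respectively. Then*
$$(\operatorname{Hom}(E,E')\otimes\mathbb C[V])^G\xrightarrow{\ \sim\ }R\Gamma\big([V^\theta/G],\operatorname{Hom}(E,E')\otimes\mathcal O\big).$$

*Proof.* Moving $\theta$ within its cone, we can find $\delta\in\Delta$ and $\delta'\in\Delta'$ with $\delta'-\delta\in\mathbb R_{\ge0}\theta$. Orient each Kempf–Ness cocharacter $\gamma$ so that $\langle\gamma,\theta\rangle<0$.

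Teleman's quantization theorem [Te], in the form [HL, Thm. 3.29], gives the isomorphism when all $\gamma$-weights of $\operatorname{Hom}(E,E')$ are smaller than the weight of the determinant of the conormal bundle of the stratum. That weight is $\eta_\gamma$, because the summand $\mathfrak g\subset V$ cancels the orbit directions. The weights of $\operatorname{Hom}(E,E')$ lie in the interior of $\delta'-\delta+2\nabla$, so the inequality holds. ∎

### 2.2. Large primes

Choose split models over $\mathbb Z[1/m]$. Until §3.4, we work over $k=\overline{\mathbb F_p(t)}$ and keep the same notation. Fix a finite set $\mathcal D$ of alcoves containing a representative of each translation class.

Call a finite-dimensional $G$-module **small** if its weights lie in $X^*(G)_{\mathbb R}+2\nabla$. Up to twisting by characters, there are finitely many small simple modules.

**Lemma 2.3.** *The following hold for $p\gg0$ and every generic $\theta$.*

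1. *The map $\mu$ is flat, $G$ acts freely on $C^\theta$, and $[V^\theta/G]$ is a separated tame Deligne–Mumford stack.*
2. *We have $H^{>0}(G,k[C])=0$. For small $E,E'$, we have $H^{>0}(G,\operatorname{Hom}(E,E')\otimes k[V])=0$.*
3. *Lemma 2.2 holds over $k$ for alcoves in $\mathcal D$.*
4. *We have $H^{>0}(X_\theta,L_\chi)=0$ for every $\chi$ in the closed cone of $\theta$.*

*Proof.* Part (1) follows by spreading out.

For large $p$, small modules and the exterior powers of $V^*$ and $\mathfrak g$ are sums of simple Weyl modules, so they have good filtrations. Modules with good filtrations are $G$-acyclic, and they are closed under tensor products and cokernels of injections [Ja, II.4]. Induction with the Koszul complex gives good filtrations on $k[V]$ and its summand $k[M]$. The Koszul complex of $\mu$ then gives one on $k[C]$. This proves (2), and shows that the invariants in (3) commute with reduction modulo $p$.

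Part (3) now concerns finitely many coherent sheaves on tame stacks proper over affine schemes of finite type. It therefore follows from characteristic $0$ by generic flatness.

In characteristic $0$, part (4) is Kawamata–Viehweg vanishing. Choose generators $\chi_i$ of the monoid of lattice points in the closed cone. The total space of $\bigoplus L_{\chi_i}^{-1}$ is proper over its affinization, and its structure sheaf has no higher cohomology. Spreading out this one statement gives (4) for all $\chi$ at once. ∎

### 2.3. An equivariant splitting

Let $D$ be the Weyl algebra of $N$. It is Azumaya over its center $S=k[M^{(1)}]$. Write $\mathfrak m\subset S$ for the ideal of the origin, and use hats on $S$-modules for $\mathfrak m$-adic completion. A **formal equivariant module** is a finitely generated $\widehat S$-module with compatible equivariant structures on its quotients by powers of $\mathfrak m$.

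The action on $k[N]$ differentiates to an equivariant map $\Phi\colon\mathfrak g\to D$. The central elements $\Phi(\xi)^p-\Phi(\xi^{[p]})$ are the equations of $C^{(1)}$. Thus $\Phi$ becomes a homomorphism of restricted Lie algebras in
$$\overline D=D\otimes_S\overline S,\qquad \overline S=k[C^{(1)}].$$

**Proposition 2.4.** *There is a formal $G$-equivariant $\overline D$-module $\widehat W$, free over the completion of $\overline S$ and with fiber $W$, on which the differential of the $G$-action is $\Phi$.*

*Proof.* Put $D_n=\overline D/\mathfrak m^n\overline D$. The module $W_1=W$ has the required properties over $D_1$. Suppose that $W_n$ has been constructed, and put $I=\mathfrak m^n\overline S/\mathfrak m^{n+1}\overline S$. Lifting an idempotent gives a splitting module $W'$ for $D_{n+1}$ which lifts $W_n$.

For a commutative $k$-algebra $A$, let $\widetilde G(A)$ be the group of pairs $(g,f)$ as follows: $g\in G(A)$, and $f$ is an automorphism of $W'\otimes A$ which is $g$-semilinear over $D_{n+1}\otimes A$ and reduces to the action of $g$ on $W_n\otimes A$.

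Every $g$ has such a lift, since $W'$ is projective. The automorphisms of a splitting module are scalars, so we obtain an extension
$$1\to I\to\widetilde G\to G\to1 .$$

Through $\Phi$, the module $W'$ is a restricted $\mathfrak g$-module. This splits the extension over the Frobenius kernel $G_1$. The image of $G_1$ is normal in $\widetilde G$, because $\Phi$ is equivariant. Hence $\widetilde G/G_1$ is an extension of $G^{(1)}$ by $I$.

Since $G^{(1)}$ is affine, this extension has a section as a map of schemes. It is therefore classified by an element of $H^2(G^{(1)},I)$, and this group vanishes by Lemma 2.3(2). The preimage in $\widetilde G$ of a splitting maps isomorphically to $G$ and contains the chosen copy of $G_1$. It defines the required action on $W_{n+1}=W'$. ∎

For $\lambda\in X^*(G)$, define
$$Q_\lambda=\big(D/(\Phi+d\lambda)(\mathfrak g)D\big)\otimes k_\lambda,\qquad
\widehat{\mathcal T}_\lambda=Q_\lambda\otimes_D\widehat W=(\widehat W\otimes k_\lambda)_{\mathfrak g}.$$
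The identity $d\lambda(\xi)^p=d\lambda(\xi^{[p]})$ shows that $Q_\lambda$ is a right $\overline D$-module. The group $G_1$ acts trivially on $\widehat{\mathcal T}_\lambda$, so this module is $G^{(1)}$-equivariant. It satisfies
$$\widehat{\mathcal T}_{\lambda+p\chi}=\widehat{\mathcal T}_\lambda\otimes\chi^{(1)}.\tag{2.1}$$

### 2.4. The weight estimate

Let $\Sigma$ be the convex hull of the weights of $\bigwedge^\bullet\mathfrak g$.

**Proposition 2.5.** *The module $\operatorname{Tor}^S_i(\widehat{\mathcal T}_\lambda,k)$ vanishes for $i>\dim G$. Its $T^{(1)}$-weights lie in*
$$\delta(\lambda)+\tfrac{p-1}{p}\nabla+\tfrac1p\Sigma .$$

*Proof.* The Chevalley–Eilenberg complex $k_\lambda\otimes\bigwedge^\bullet\mathfrak g\otimes D$ resolves $Q_\lambda$, because its associated graded is the Koszul complex of the flat map $\mu$. Its terms are free over $S$. Thus $\operatorname{Tor}_i^S(Q_\lambda,k)$ is a subquotient of
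$$k_\lambda\otimes\textstyle\bigwedge^i\mathfrak g\otimes W\otimes W^*.$$

On the other hand, Morita equivalence gives $\widehat Q_\lambda\cong\widehat{\mathcal T}_\lambda\otimes\widehat W^*$. Since $T$ is linearly reductive, $\widehat W^*$ is $T$-equivariantly free on $W^*$. Hence, as $T$-modules,
$$\operatorname{Tor}_i^S(Q_\lambda,k)\cong\operatorname{Tor}_i^S(\widehat{\mathcal T}_\lambda,k)\otimes W^*.$$
This proves the vanishing.

The convex hull of the weights of $W$ is $P=(p-1)(\nabla-\frac12\det N)$. If $\chi$ is a $T^{(1)}$-weight of the Tor module, then
$$p\chi+(-P)\subset\lambda+\Sigma+P+(-P).$$
Comparing support functions cancels the summand $-P$. Now divide by $p$. ∎

In particular, these Tor modules are small for $p\gg0$.

We say that $\lambda$ **belongs to** $\Delta$ if $\delta(\lambda)\in\Delta$ and all the Tor weights lie in $\Lambda_\Delta$. For each facet normal $\gamma$, Proposition 2.5 gives
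$$|\langle\gamma,\chi-\delta(\lambda)\rangle|\le\eta_\gamma/2+O(1/p).$$
Since $\langle\gamma,\chi\rangle$ is an integer, we obtain the following.

**Corollary 2.6.** *There is a constant $c_0$ such that $\lambda$ belongs to $\Delta$ whenever $\delta(\lambda)\in\Delta$ has distance greater than $c_0/p$ from the walls.*

From now on, we use the $\mathbb F_p$-structures to identify $G^{(1)},M^{(1)},X_\theta^{(1)}$ with $G,M,X_\theta$.

### 2.5. Algebraization

Let $R$ be the completion of $S^G$ at the origin. A subscript $R$ denotes base change along $S^G\to R$.

Every nonempty closed invariant subset of $\operatorname{Spec}S_R$ contains the origin. Indeed, its image in $\operatorname{Spec}R$ is closed, so it meets the null cone. It follows that every finitely generated equivariant $S_R$-module injects into its $\mathfrak m$-adic completion.

**Lemma 2.7.** *Let $\mathcal N$ be a formal equivariant module for which all $E_i=\operatorname{Tor}^S_i(\mathcal N,k)$ are small. Then $\mathcal N$ is the completion of an equivariant $S_R$-module with a resolution by the $E_i\otimes S_R$. Completion is fully faithful on modules with such resolutions.*

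*Proof.* Work in the abelian category of pro-finite-dimensional $G$-modules, which is dual to the category of rational modules. The Koszul resolution of the diagonal represents $\mathcal N_n=\mathcal N\otimes^L_SS/\mathfrak m^n$ by a complex in this category. We have triangles
$$\mathcal N_1\otimes S_n\to\mathcal N_{n+1}\to\mathcal N_n ,$$
where $S_n$ is the part of $S$ of degree $n$.

By Lemma 2.3(2), the groups $\operatorname{Ext}^{i+1}_G(E_0,E_i\otimes S_n)$ vanish for all $i,n\ge0$. The identity of $E_0$ therefore lifts successively to maps $E_0\to\mathcal N_n$. Taking $H^0$ and passing to the limit gives an equivariant minimal surjection $E_0\otimes\widehat S\to\mathcal N$. Repeating the argument for its kernel gives a resolution $E_\bullet\otimes\widehat S$.

Modules of covariants are finitely generated, so
$$\operatorname{Hom}_G(E,E'\otimes\widehat S)=\operatorname{Hom}_G(E,E'\otimes S_R).\tag{2.2}$$
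Thus the differentials are defined over $S_R$. The resulting complex is a resolution, because completion detects zero modules.

Finally, Lemma 2.3(2) shows that in both settings morphisms are computed by the complex of equivariant maps between the resolutions. These two complexes agree by (2.2). ∎

Let $\mathcal T_\lambda$ be the algebraization of $\widehat{\mathcal T}_\lambda$. It is a module on $C_R$ whose projective dimension over $S_R$ is at most $\dim G=\operatorname{codim}C$. It is therefore maximal Cohen–Macaulay.

## 3. Passing to the resolutions

### 3.1. Splitting bundles

Fix a generic $\theta$ and put $X=X_\theta$. The restriction of $\mathcal T_\lambda$ to $C_R^\theta$ descends to a sheaf $\mathcal E_\lambda$ on $X_R$. This is a vector bundle, since it is maximal Cohen–Macaulay and $X_R$ is regular.

The module
$$\operatorname{Hom}_D(Q_\lambda,Q_{\lambda'})=(Q_{\lambda'}\otimes k_{-\lambda})^{G_1}$$
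descends to a sheaf $\mathcal A_{\lambda',\lambda}$ on $X$. For $\lambda'=\lambda$ this is the usual quantum Hamiltonian reduction [BFG, §4]. In general it is a quantized line bundle.

More precisely, the Rees construction for the Bernstein filtration extends it to a $\mathbb G_m$-equivariant bundle $\mathcal A^h_{\lambda',\lambda}$ on $X\times\mathbb A^1_h$. The fiber at $h=0$ is the Frobenius pushforward $F_*L_{\lambda'-\lambda}$. Here invariants commute with specialization because $G_1$ acts freely on $C^\theta$. By graded Nakayama, these bimodules are invertible. The same principle and Lemma 2.3(4) give
$$H^{>0}(X,\mathcal A_{\lambda',\lambda})=0\quad\text{if $\lambda'-\lambda$ is in the closed cone of $\theta$.}\tag{3.1}$$

**Proposition 3.1.** *On $X_R$, there are isomorphisms $\mathcal A_{\lambda',\lambda}\cong\mathcal Hom(\mathcal E_\lambda,\mathcal E_{\lambda'})$ compatible with composition. In particular, $\mathcal E_\lambda$ splits $\mathcal A_{\lambda,\lambda}$.*

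*Proof.* By Morita equivalence, the modules
$$\mathcal B=\operatorname{Hom}_D(Q_\lambda,Q_{\lambda'})_R,\qquad \mathcal B'=\operatorname{Hom}_{S_R}(\mathcal T_\lambda,\mathcal T_{\lambda'})$$
have the same completion, compatibly with composition. We regard both as submodules of it.

Let $\mathcal B_0\subset\mathcal B$ be generated by the semi-invariants. Each semi-invariant gives an equivariant map from $\widehat{\mathcal T}_\lambda$ to a character twist of $\widehat{\mathcal T}_{\lambda'}$. By Lemma 2.7, it lies in $\mathcal B'$. Hence $\mathcal B_0\subset\mathcal B'$.

The quotients $\mathcal B/\mathcal B_0$ and $\mathcal B'/\mathcal B_0$ have the same completion, and so the same annihilator. The first vanishes on $C_R^\theta$, because the action there is free and $L_\theta$ is ample. Thus the second vanishes there too. ∎

### 3.2. Restriction to the stable locus

A **$\Delta$-resolution** is a finite equivariant resolution by modules $E\otimes S_R$, where $E$ has weights in $\Lambda_\Delta$. The next proof adapts the use of matrix factorizations in [HLS, §5].

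**Proposition 3.2.** *Let $\Delta,\Delta'\in\mathcal D$ form a $\theta$-positive pair. Let $\mathcal F,\mathcal F'$ be equivariant modules on $C_R$ with a $\Delta$-resolution and a $\Delta'$-resolution respectively. Then restriction is an isomorphism*
$$\operatorname{Ext}^\bullet_{[C_R/G]}(\mathcal F,\mathcal F')\cong\operatorname{Ext}^\bullet_{X_R}(\mathcal F|_{X_R},\mathcal F'|_{X_R}).$$
*The same holds with $S^G$ in place of $R$, and over $\mathbb C$.*

*Proof.* Let $(P,d_0)$ be the resolution of $\mathcal F$, with $P_i=E_i\otimes S_R$. Let $w(x,\xi)=\langle\mu(x),\xi\rangle$, a function on $V$.

We first extend $d_0$ to an equivariant operator $d=\sum_{j\ge0}d_j$ on $P\otimes k[\mathfrak g]$ with $d^2=w$. The term $d_j$ is to have cohomological degree $1-2j$ on $P$ and degree $j$ in $\xi$. By Lemma 2.3(2), the obstruction to choosing it lies in
$$\operatorname{Ext}^{2-2j}_{[M_R/G]}(\mathcal F,\mathcal F\otimes\operatorname{Sym}^j\mathfrak g^*).$$
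For $j=1$, the obstruction is the action of $\mu$ on $\mathcal F$, which is zero. For $j>1$, the group vanishes.

Put $\mathfrak g^*$ in degree $2$. By the Shamash–Eisenbud construction [Ei, §7], the complex
$$\mathcal H=\operatorname{Hom}_{S_R}(P,\mathcal F')\otimes k[\mathfrak g],$$
with differential induced by $d$, computes $R\mathcal Hom_{C_R}(\mathcal F,\mathcal F')$.

Each module $E_i^*\otimes\mathcal F'\otimes k[\mathfrak g]$ has a finite resolution by modules $\operatorname{Hom}(E_i,E')\otimes k[V]_R$. By Lemma 2.3(2)–(3), it has no higher cohomology on either $[V_R/G]$ or $[V_R^\theta/G]$, and it has the same sections on both.

Cover $V^\theta$ by finitely many nonvanishing loci of semi-invariants that are homogeneous in $\xi$. Include enough semi-invariants independent of $\xi$ to cover $M^\theta\times\mathfrak g$. We obtain maps to total Čech complexes:
$$\mathcal H^G\longrightarrow\check C(V^\theta,\mathcal H)^G\longrightarrow\check C(M^\theta\times\mathfrak g,\mathcal H)^G.$$
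The outer complexes compute the two Ext groups in the statement. The first arrow is a quasi-isomorphism by the preceding paragraph.

For the second arrow, recall that a matrix factorization of $w$ is locally contractible away from the critical locus of $w$. This remains true after the regular base change to $R$. At a critical point $(x,\xi)$ we have $\xi x=0$, so $\xi$ lies in the Lie algebra of the stabilizer of $(x,\xi)$. On $V^\theta$ this forces $\xi=0$.

Thus the cohomology of $\mathcal H$ on $V^\theta$ is supported on the closed subset $M^\theta\times\{0\}$, which lies in $M^\theta\times\mathfrak g$. Taking invariants is exact on our affine open sets, by tameness. The second arrow is therefore an isomorphism on the second pages of the two Čech spectral sequences. ∎

**Corollary 3.3.** *If $\lambda,\lambda'$ belong to alcoves in $\mathcal D$, then $\operatorname{Ext}^{>0}_{[C_R/G]}(\mathcal T_\lambda,\mathcal T_{\lambda'})=0$. If they belong to the same alcove, then $\operatorname{Ext}^{>0}(\mathcal E_\lambda,\mathcal E_{\lambda'})=0$ on every resolution.*

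*Proof.* Choose $\theta$ with $\lambda'-\lambda$ in its closed cone, and apply Propositions 3.1 and 3.2 together with (3.1). When the alcoves agree, Proposition 3.2 transfers the vanishing to every other resolution. ∎

### 3.3. Generation

**Theorem 3.4.** *There is a constant $c$ such that, for $p\gg0$, the bundle $\mathcal E_\lambda$ is a tilting generator on every $X_{\theta,R}$ whenever $\delta(\lambda)$ has distance greater than $c/p$ from the walls.*

*Proof.* By (2.1), we may assume that $\delta(\lambda)\in\Delta\in\mathcal D$. It suffices to treat one $\theta$ from each cone, chosen so that $L=L_\theta$ is globally generated.

Put $s=\dim X+1$. Over $\mathbb Z[1/m]$, choose a graded exact sequence
$$(L^{-a_s})^{\oplus b_s}\to\cdots\to(L^{-a_1})^{\oplus b_1}\to\mathcal O_X\to0,\qquad a_1=1,\quad a_i\ge1.$$
By Serre vanishing, we can arrange that the image of the $i$th term, twisted by $L^{a_i}$, has no higher cohomology. Put $r=\max a_i$. This number is independent of $p$.

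For any $\nu$, the sequence lifts one step at a time to a sequence of right $\mathcal A^h_{\nu,\nu}$-modules, with $\mathcal A^h_{\nu-a\theta,\nu}$ in place of $L^{-a}$. Indeed, the cohomology vanishing lifts the generating sections, and graded Nakayama preserves surjectivity. Set $h=1$ and tensor with $\mathcal E_\nu$. This gives an exact sequence
$$P_s\to\cdots\to P_1\to\mathcal E_\nu\to0,\qquad P_i=\mathcal E_{\nu-a_i\theta}^{\oplus b_i}.$$
Let $K_i$ be the kernel of the map out of $P_i$. Since $s>\dim X$, we have $\operatorname{Ext}^s(\mathcal E_\nu,K_s)=0$. This has two consequences.

(a) For every $\nu$, the bundle $\mathcal E_\nu$ is a summand of the complex $P_\bullet$. It therefore lies in the thick subcategory generated by $\mathcal E_{\nu-\theta},\dots,\mathcal E_{\nu-r\theta}$.

(b) Suppose that $\nu,\nu-\theta,\dots,\nu-r\theta$ all belong to $\Delta$. Then Corollary 3.3 gives
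$$\operatorname{Ext}^1(\mathcal E_\nu,K_1)\cong\cdots\cong\operatorname{Ext}^s(\mathcal E_\nu,K_s)=0.$$
Hence $\mathcal E_\nu$ is a summand of $P_1=\mathcal E_{\nu-\theta}^{\oplus b_1}$.

Take $c\ge c_0+r\|\theta\|$. By Corollary 2.6, the character $\lambda+j\theta$ belongs to $\Delta$ for $|j|\le r$. Let $\mathcal C$ be the thick subcategory generated by $\mathcal E_\lambda$. By (b), it contains $\mathcal E_{\lambda+j\theta}$ for $0\le j\le r$. By (a), it then contains this bundle for all $j\ge0$.

In view of (2.1), the category $\mathcal C$ contains $\mathcal E_\lambda\otimes L^j$ for all $j\ge0$. These objects generate, since $L$ is ample and $\mathcal E_\lambda$ has positive rank. Corollary 3.3 supplies the vanishing of higher self-extensions. ∎

This completes the proof of Theorem B. Two tilting generators whose sum has no higher self-extensions have the same indecomposable summands. So for fixed $p$, the summands of these generators depend only on the alcove.

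### 3.4. Returning to characteristic 0

Fix $\lambda$ as in Theorem 3.4, belonging to $\Delta\in\mathcal D$.

**Lemma 3.5.** *The module $\mathcal T_\lambda$ is the base change to $R$ of a graded equivariant $k[C]$-module.*

*Proof.* A vector bundle on $X_R$ with no higher self-extensions comes from a $\mathbb G_m$-equivariant bundle on $X$ (Vologodsky's appendix to [BF]; compare [Ka, Thm. 1.8]). Hence $t^*\mathcal E_\lambda\cong\mathcal E_\lambda$, where $t\in k^*$ is our transcendental element. By Proposition 3.2, we also have $t^*\mathcal T_\lambda\cong\mathcal T_\lambda$.

We obtain an equivariant automorphism $\phi$ of $\widehat{\mathcal T}_\lambda$ with $\phi(fx)=t^nf\phi(x)$ for $f\in S_n$. Its generalized eigenspaces are finite-dimensional and $G$-stable. The eigenvalues lie in finitely many cosets of $t^{\mathbb Z}$. Choosing a representative of each coset turns the sum of the generalized eigenspaces into a finitely generated graded module with completion $\widehat{\mathcal T}_\lambda$.

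The resolution of Lemma 2.7 can be constructed in the graded category as well. The full faithfulness in that lemma then finishes the proof. ∎

**Proposition 3.6.** *This graded module lifts to a graded equivariant maximal Cohen–Macaulay module $\mathcal T_\Delta$ over $\mathbb C[C]$, which lies in $\mathcal W_\Delta$. Its restriction $\mathcal E_{\Delta,\theta}$ to each $X_\theta$ is the lift of $\mathcal E_\lambda$ and is a tilting generator.*

*Proof.* Let $\mathbb O$ be the ring of Witt vectors of $k$. The obstructions to graded equivariant lifting over the rings $\mathbb O/p^n$ lie in $\operatorname{Ext}^2_{[C/G]}$, and they vanish by Corollary 3.3. Take the limit of the lifts in each degree. Each degree has a fixed finite set of weights, so the limit is a $G_{\mathbb O}$-module. We obtain a finitely generated graded module, flat over $\mathbb O$. Extend scalars along an embedding $\mathbb O\subset\mathbb C$.

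By semicontinuity, the Tor modules of $\mathcal T_\Delta$ at the origin have weights in $\Lambda_\Delta$ and vanish above degree $\dim G$. Its minimal graded resolution therefore shows that it lies in $\mathcal W_\Delta$ and is maximal Cohen–Macaulay.

Let $\mathcal E$ be the restriction of the lift to $X_{\theta,\mathbb O}$. By graded Nakayama, it is a vector bundle with no higher self-extensions. It is the unique lift of its reduction, because that reduction has $\operatorname{Ext}^1=0$. For every $j$, the cone of
$$R\operatorname{Hom}(\mathcal E,L^j)\otimes^L_{\operatorname{End}\mathcal E}\mathcal E\to L^j$$
is graded, bounded above, coherent and zero modulo $p$. Hence it vanishes, and $\mathcal E$ generates. ∎

## 4. Wall-crossing and Schobers

Choose one parameter as in Theorem 3.4 for each $\Delta\in\mathcal D$. Given two of them, $\lambda$ and $\lambda'$, choose $\theta$ with $\lambda'-\lambda$ in its closed cone. The **wall-crossing functor** is derived tensor product with the translation bimodule
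$$\mathsf B_{\lambda',\lambda}=\Gamma(X_{\theta,R},\mathcal A_{\lambda',\lambda})=\operatorname{Hom}(\mathcal E_\lambda,\mathcal E_{\lambda'}).$$
By (3.1), this bimodule lifts flatly with the splitting bundles. In characteristic $0$ it becomes
$$\mathsf B_{\Delta',\Delta}=R\operatorname{Hom}_{X_\theta}(\mathcal E_{\Delta,\theta},\mathcal E_{\Delta',\theta}),$$
which is concentrated in degree $0$. Proposition 3.2 over $\mathbb C$ gives
$$R\operatorname{Hom}_{[C/G]}(\mathcal T_\Delta,\mathcal T_{\Delta'})=\mathsf B_{\Delta',\Delta}.\tag{4.1}$$

*Proof of Theorem A.* Put $A_\Delta=\operatorname{End}\mathcal T_\Delta$. Restriction identifies this algebra with $\operatorname{End}\mathcal E_{\Delta,\theta}$ for every $\theta$. The functor $\operatorname{res}_{\Delta,\theta}$ is an equivalence and $\mathcal E_{\Delta,\theta}$ is a tilting generator, so $\mathcal T_\Delta$ is a tilting generator of $\mathcal W_\Delta$. We obtain an equivalence
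$$\Psi_\Delta=-\otimes^L_{A_\Delta}\mathcal T_\Delta\colon D^b(\text{mod-}A_\Delta)\xrightarrow{\sim}\mathcal W_\Delta,$$
and it satisfies
$$\operatorname{res}_{\Delta,\theta}\Psi_\Delta=-\otimes^L_{A_\Delta}\mathcal E_{\Delta,\theta}.$$

It follows that
$$\operatorname{res}_{\Delta,\theta'}\operatorname{res}_{\Delta,\theta}^{-1}\cong R\operatorname{Hom}(\mathcal E_{\Delta,\theta},-)\otimes^L_{A_\Delta}\mathcal E_{\Delta,\theta'}.$$
The right side is Kaledin's equivalence between the two resolutions.

Similarly, with $\theta$ chosen as in the definition of the translation bimodule,
$$\Psi_\Delta^{-1}\operatorname{res}_{\Delta,\theta}^{-1}\operatorname{res}_{\Delta',\theta}\Psi_{\Delta'}\cong-\otimes^L_{A_{\Delta'}}\mathsf B_{\Delta',\Delta}.$$
The right side is the wall-crossing functor.

Finally, by (2.1), translating the parameter by $p\chi$ corresponds to twisting the window by $\chi$. Enlarge $\mathcal D$ to contain representatives of all pairs of adjacent alcoves. We have then identified generators of the groupoid action, and their relations hold by [HLS]. ∎

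In Webster's Schober, the category on a face of the arrangement comes from the matrix algebra of translation bimodules between the adjacent alcoves. A geometric description of these categories was left open in [W, §4.5]. For Higgs branches, (4.1) supplies one.

**Corollary 4.1.** *Let $\sigma$ be a face whose adjacent alcoves lie in $\mathcal D$. Let $A_\sigma=\bigoplus\mathsf B_{\Delta',\Delta}$, summed over pairs of these alcoves. Then $\operatorname{Perf}(A_\sigma)$ is equivalent to the thick subcategory of $D^b([C/G])$ generated by the adjacent windows.*

*Proof.* The object $\bigoplus\mathcal T_\Delta$ generates this subcategory. By (4.1), its derived endomorphism algebra is $A_\sigma$. ∎

**Remark 4.2.** Suppose that a resolved Coulomb branch is identified with $X_\theta$, compatibly with the quantizations and quantized line bundles in characteristic $p$. Then Webster's splitting bundle for the spherical quantization differs from ours by a line bundle. His twisting functors are tensor products with the same translation bimodules [W, §4.2]. Under this identification, Theorem A says that they are window equivalences.

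## 5. Arbitrary symplectic varieties

Let $X$ be a smooth symplectic variety of dimension $2n$ over an algebraically closed field $k$ of characteristic $p>2$. A **Frobenius-constant quantization** [BK] is a flat, complete quantization $\mathcal O_h$ over $k[[h]]$ with a central algebra map $s\colon\mathcal O_{X^{(1)}}\to\mathcal O_h$. This map is required to satisfy $s(f^p)\equiv\tilde f^p\pmod{h^{p-1}}$ for every lift $\tilde f$ of $f$.

For a symplectic vector space, the map $v\mapsto v^p$ into its Weyl algebra is additive. The quotient by these elements is a matrix algebra of size $p^n$, on which $Sp_{2n}$ acts. Since $Sp_{2n}$ is simply connected, the action comes from a representation $W$, the Weil representation (compare [SZ]). Its weights are $\sum a_i\varepsilon_i$ with $|a_i|\le\frac{p-1}2$, each with multiplicity one.

**Theorem 5.1.** *Put $u^2=h$, and let $F\colon X\to X^{(1)}$ be the Frobenius map. There is a canonical Azumaya algebra $\mathcal R$ over $\mathcal O_X[[u]]$ with*
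$$\mathcal R[u^{-1}]=F^*\mathcal O_h\otimes_{k[[h]]}k((u)),\qquad \mathcal R/u\mathcal R\cong\mathcal End\,W(T_X).$$

*Proof.* We use Fedosov's filtration, in which $h$ has twice the degree of a coordinate. Put $\mathcal B=F^*\mathcal O_h\otimes_{k[[h]]}k[[u]]$. Let $\mathcal M$ be the kernel of the map $\mathcal B\to\mathcal O_X$ obtained by setting $u=0$ and multiplying. Define
$$\mathcal R=\sum_{j\ge0}u^{-j}\mathcal M^j.$$

Choose étale coordinates $f_i$ and put $z_i=1\otimes\tilde f_i-f_i\otimes1$. The ordered monomials $z^a$ with $0\le a_i<p$ form a basis of $\mathcal B$ over $\mathcal O_X[[u]]$. The ideal $\mathcal M$ is generated by $u$ and the $z_i$. We have
$$[z_i,z_j]\in u^2\big(\{f_i,f_j\}\otimes1+\mathcal M\big),\qquad z_i^p\in u^{2p-2}\mathcal B .$$

Give $u$ and each $z_i$ degree one, and use these relations to rewrite words as ordered monomials. Each correction term has at least the original degree and a strictly larger power of $u$. It follows that $\mathcal M^j$ is spanned by the elements $u^bz^a$ with $b+|a|\ge j$. Hence $\mathcal R$ is free on the ordered monomials in $v_i=z_i/u$ with exponents less than $p$.

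In $\mathcal R/u\mathcal R$, we have $[v_i,v_j]=\{f_i,f_j\}$. We also have $v_i^p=0$, since $p>2$. The map
$$f\longmapsto(1\otimes\tilde f-f\otimes1)/u$$
is a derivation into $\mathcal R/u\mathcal R$, independent of the choice of lift. It identifies this algebra globally with the reduced Weyl algebra of $\Omega^1_X\cong T_X$, which is $\mathcal End\,W(T_X)$. A locally free algebra with Azumaya special fiber is Azumaya. ∎

**Corollary 5.2.** *Let $f\colon\mathbb P^1\to X$ satisfy $f^*T_X=\bigoplus_{i=1}^n\mathcal O(d_i)\oplus\mathcal O(-d_i)$, with $d_i\ge0$. Let $\bigoplus_j\mathcal O(e_j)$ split the pullback of $\mathcal O_h$ along $f^{(1)}$, over $\overline{k((h))}$, and let $\bar e$ be the average of the $e_j$. Then every convex function $\psi$ satisfies*
$$\sum_j\psi(e_j-\bar e)\ \le\sum_{|a_i|\le(p-1)/2}\psi\Big(\frac1p\sum_ia_id_i\Big).$$
*In particular, $|e_j-\bar e|\le\frac{p-1}{2p}\sum d_i$ for all $j$.*

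*Proof.* A symplectic bundle on $\mathbb P^1$ reduces to a maximal torus, so $W(f^*T_X)=\bigoplus_a\mathcal O(\sum a_id_i)$.

Since $H^2(\mathbb P^1,\mathcal O)=0$, this splitting of $f^*\mathcal R/u$ lifts to all orders. The lift algebraizes to a bundle on $\mathbb P^1_{k[[u]]}$ of degree zero. Its geometric generic fiber differs from $\bigoplus\mathcal O(pe_j)$ by a line bundle, and so has splitting type $\big(p(e_j-\bar e)\big)_j$.

The splitting type of a special fiber majorizes that of the generic fiber. This is the stated inequality. ∎

This proves Theorem C. The bound is sharp: on the zero section of $T^*\mathbb P^1$, the splitting bundle $F_*\mathcal O=\mathcal O\oplus\mathcal O(-1)^{p-1}$ attains it.
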